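\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[hidelinks]{hyperref}
\usepackage[paper=a4paper,margin=1.2in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\conv}{{\rm conv}}
\newcommand{\vol}{{\rm Vol}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\Kol}{{\rm Kol}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}

\title{Sharp variance bounds and central limit theorems for log-concave random polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the variances of all intrinsic volumes and face numbers of a random polytope generated by an arbitrary log-concave measure on $\R^d$, up to constants depending only on $d$. In the rotationally invariant case, this shows that the lower bounds of Pafis and Pandis are sharp. For the uniform measure on a convex body, it gives the upper bounds conjectured by B\'ar\'any and Reitzner. We also prove a central limit theorem for the face numbers under every log-concave measure, and for the volume in every convex body. The main tool is an $L^2$ inequality for sums of indicators of half-spaces, which we derive from Plancherel's theorem.
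\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq2$ and let $X_1,X_2,\ldots$ be independent random vectors whose common law $\mu$ has a log-concave density on $\R^d$. We study the fluctuations of the intrinsic volumes $V_\ell$ and the face numbers $f_\ell$ of
\[
K_n=\conv\{X_1,\ldots,X_n\}.
\]
The answers are expressed through the half-space depth, the floating body and the measure of the wet part:
\[
q(x)=\inf\{\mu(H):H\ni x\text{ a closed half-space}\},\qquad F_t=\{q\geq t\},\qquad w(t)=\mu(\{q\leq t\}).
\]
We put $M_n=n\,w(1/n)$. The constants in $\lesssim$ and $\asymp$ depend only on $d$.

Suppose first that $\mu$ is uniform on a convex body of volume one. B\'ar\'any and Larman \cite{BL} showed that the expected missed volume has order $w(1/n)$. For smooth bodies of positive curvature, the orders of the variances were found in \cite{R03,R05,BFV}, and central limit theorems in \cite{R05,Vu}. For polytopes, see \cite{BR,BR2}. For an arbitrary body, B\'ar\'any and Reitzner \cite{BR} proved
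\begin{equation}\label{eq:BR}
\Var\bigl(V_d(K_n)\bigr)\gtrsim M_n/n^2,\qquad \Var\bigl(f_\ell(K_n)\bigr)\gtrsim M_n,
\end{equation}
and conjectured that these are the true orders. In the plane this was confirmed by Pardon \cite{Par1,Par2} and by B\'ar\'any and Steiger \cite{BS}. Pardon also proved the central limit theorem for all planar bodies, and Th\"ale \cite{Th} recently obtained the rate $M_n^{-1/2}$. For $d\geq3$, the central limit theorem in an arbitrary body is recorded as open in \cite{Th}.

For the Gaussian measure, the orders of the variances follow from \cite{HR,BV,CY,BT}. Pafis and Pandis \cite{PP}, whose introduction also surveys the generalized Gamma and beta models, treated all rotationally invariant log-concave measures of full support. They proved
\begin{equation}\label{eq:PP}
\Var\bigl(V_\ell(K_n)\bigr)\geq c(\mu)\,r_n^{2\ell-(d+3)/2}h_n^{(d+3)/2},\qquad
\Var\bigl(f_\ell(K_n)\bigr)\geq c(\mu)\,(r_n/h_n)^{(d-1)/2},
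\end{equation}
where $r_n$ is a critical radius and $h_n$ is the scale on which the density decays there. Without symmetry, Pafis \cite{Paf} has extended the economic cap covering theorem to log-concave measures and has announced that $\E f_\ell(K_n)\asymp M_n$.

\textbf{Our contribution.} We obtain two-sided variance bounds with no assumption beyond log-concavity. In all statements $n\geq n_0$, where $n_0$ depends only on $d$.

\begin{theorem}\label{thm:V}
For every log-concave probability measure $\mu$ on $\R^d$ and every $1\leq\ell\leq d$,
\[
\Var\bigl(V_\ell(K_n)\bigr)\asymp n\int_{\R^d}\Bigl(V_\ell\bigl(\conv\{F_{1/n},x\}\bigr)-V_\ell(F_{1/n})\Bigr)^2\,d\mu(x).
\]
\end{theorem}

\begin{theorem}\label{thm:f}
For every log-concave probability measure $\mu$ on $\R^d$ and every $0\leq\ell\leq d-1$,
\[
\Var\bigl(f_\ell(K_n)\bigr)\asymp M_n\gtrsim\log\log n.
\]
\end{theorem}

In particular, both \eqref{eq:BR} and \eqref{eq:PP} are sharp.

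\begin{corollary}\label{cor:body}
If $\mu$ is uniform on a convex body of volume one, then $\Var(V_d(K_n))\asymp M_n/n^2$ and $\Var(f_\ell(K_n))\asymp M_n$ for $0\leq\ell\leq d-1$.
\end{corollary}

\begin{corollary}\label{cor:radial}
Let $\mu$ be log-concave and rotationally invariant, with bounded or unbounded support. Define $r_n$ by $\mu(\{x_1\geq r_n\})=1/n$, and let $h_n=\E\bigl[\,|X_1|-r_n\bigm| |X_1|>r_n\bigr]$. Then
\begin{align*}
\Var\bigl(V_\ell(K_n)\bigr)&\asymp r_n^{2\ell-(d+3)/2}h_n^{(d+3)/2},&&1\leq\ell\leq d,\\
\Var\bigl(f_\ell(K_n)\bigr)&\asymp M_n\asymp(r_n/h_n)^{(d-1)/2},&&0\leq\ell\leq d-1.
\end{align*}
\end{corollary}

These parameters are equivalent to those of \cite{PP}; see Remark~\ref{rem:PP}. We turn to normal approximation. Write $\Kol(Y)$ for the Kolmogorov distance between the law of $(Y-\E Y)/\sqrt{\Var Y}$ and the standard normal law.

\begin{theorem}\label{thm:clt}
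There is $c=c(d)>0$ such that $\Kol(\Phi(K_n))\lesssim M_n^{-c}$ in each of the following cases:
\begin{enumerate}
\item[(i)] $\Phi=f_\ell$, $0\leq\ell\leq d-1$, and $\mu$ is any log-concave probability measure;
\item[(ii)] $\Phi=V_d$, and $\mu$ is uniform on any convex body;
\item[(iii)] $\Phi=V_\ell$, $1\leq\ell\leq d$, and $\mu$ is log-concave and rotationally invariant.
\end{enumerate}
\end{theorem}

The central limit theorem cannot hold for all intrinsic volumes and all $\mu$ (Remark~\ref{rem:cube}). We do not determine the best exponent $c$, and in the plane the rate of \cite{Th} is better than ours. However, that rate fails in every dimension $d\geq5$, and $c$ must tend to zero as $d$ grows.

\begin{proposition}\label{prop:cone}
Let $d\geq3$ and let $\mu$ be uniform on a cone over a $(d-1)$-dimensional ball. Then $M_n\asymp n^{(d-2)/d}$ and
\[
\Kol\bigl(V_d(K_n)\bigr)\gtrsim M_n^{-1/(d-2)}(\log n)^{-2(d-1)}.
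\]
\end{proposition}

As in \cite{R03}, the upper bounds come from the second moment of the change caused by one new point. The difficulty is that this point may lie in very many caps of measure $1/n$. We show in Theorem~\ref{thm:L2} that the indicators of these caps are nevertheless almost orthogonal in $L^2(\mu)$. For the central limit theorem, we strengthen this estimate to uniform integrability by Widman's hole-filling device \cite{Wid}, and then apply a martingale theorem.

Several ingredients have precedents. The family of caps in Section~\ref{sec:param} is a variant of the cap coverings of \cite{BL,Paf}. The use of Kubota's formula follows \cite{BFV,BT,PP}, and the stacking configuration for face numbers is in the spirit of \cite{R05,BR,PP}. The way we pass from that configuration to a variance bound is related to the reverse Poincar\'e inequality of \cite{ST}. Lemma~\ref{lem:kernel} is an instance of the classical method of analytic families of operators. A related $L^2$ bound, for the Hilbert matrix of a convex domain, appears in \cite{Bam}.

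\section{Notation and background information}

The letters $c,C$ denote positive constants that depend only on $d$ and may change at each occurrence. For $\lambda\geq2$ we absorb constant factors into $\lambda^C$. The Euclidean norm is $|\cdot|$, the density of $\mu$ is $f=e^{-\psi}$, and $\mu_G$ is the normalized restriction of $\mu$ to $G$. A \emph{half-space} is a non-empty set $\{a\geq0\}$ with $a\not\equiv0$ affine, so that $\R^d$ counts as a half-space. For an ellipsoid $E$, the dilate $\theta E$ is taken about its center.

For a compact convex set $K$ with support function $h_K$, we write
\[
G_v(K)=\{x:\ip xv\geq h_K(v)\},\qquad K^v=K\cap G_v(K).
\]
Kubota's formula states that $V_\ell(K)=c_{d,\ell}\int\vol_\ell(P_LK)\,dL$. Here $P_L$ is the orthogonal projection onto $L$ and $dL$ is the Haar probability measure on $\ell$-dimensional subspaces.

There is $r_0=r_0(d)>0$ such that every isotropic log-concave density $g$ on $\R^d$ satisfies
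\begin{equation}\label{eq:iso}
g(x)\geq c\quad\text{for }|x|\leq r_0,\qquad g(x)\leq Ce^{-c|x|}\quad\text{for all }x.
\end{equation}
These standard bounds follow from \cite[Section~5]{LV}. We also use the following probabilistic facts.

\begin{enumerate}
\item[(P1)] (Haussler \cite{Hau}.) Let $\nu$ be a probability measure on $\R^d$ and $0<\varepsilon<1$. A family of half-spaces whose pairwise symmetric differences have $\nu$-measure at least $\varepsilon$ has at most $C\varepsilon^{-(d+1)}$ members.
\item[(P2)] (Efron--Stein.) If $Z$ is a function of independent variables and $Z^{(j)}$ is obtained by resampling the $j$-th one, then $\Var Z\leq\frac12\sum_j\E(Z-Z^{(j)})^2$.
\item[(P3)] (Heyde and Brown \cite{HB}.) Let $\xi_k$ be martingale differences with respect to $(\mathcal F_k)$. Put $s^2=\sum_k\E\xi_k^2$ and $V=\sum_k\E[\xi_k^2\mid\mathcal F_{k-1}]$. Then
\[
\Kol\Bigl(\sum_k\xi_k\Bigr)\leq C\Bigl(s^{-4}\Bigl(\sum_k\E\xi_k^4+\Var V\Bigr)\Bigr)^{1/5}.
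\]
\item[(P4)] Consider at most $d+1$ disjoint sets of measure $\asymp1/n$, and a further set of measure $\lesssim1/n$ disjoint from them. A sample of size between $n/3$ and $n$ has, with probability at least $c$, exactly one point in each of the former and none in the latter. This is immediate from the multinomial formula.
\end{enumerate}

\section{Definition of parameters and auxiliary estimates}\label{sec:param}

Let $G$ be a closed convex set with $\mu(G)>0$. Let $z_G$ and $\Sigma_G$ be the barycenter and covariance matrix of the log-concave measure $\mu_G$. Set
\[
\|x\|_G=|\Sigma_G^{-1/2}x|,\qquad E_G=\{x:\|x-z_G\|_G\leq r_0\},
\]
and denote the dual norm by $\|\cdot\|_G^*$.

\begin{lemma}\label{lem:cap}
Write $z=z_G$ and $\|\cdot\|=\|\cdot\|_G$.
\begin{enumerate}
\item[(i)] $E_G\subseteq G$, $f\asymp\mu(G)/\vol_d(E_G)$ on $E_G$, and $q\gtrsim\mu(G)$ on $\frac12E_G$.
\item[(ii)] $f(x)\leq f(z)e^{C\|x-z\|}$ on $\R^d$, and $f(x)\lesssim f(z)e^{-c\|x-z\|}$ on $G$.
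\item[(iii)] There is $\varepsilon_0=\varepsilon_0(d)\in(0,1/2]$ with the following property. If $G=\{\ip\cdot\eta\geq b\}$ with $\|\eta\|_G^*=1$, then $f(x)\lesssim f(z)e^{-c\|x-z\|}$ on
\[
G^+=G\cup\{x:\ip{x-z}\eta\geq-\varepsilon_0\|x-z\|\}.
\]
In particular, $\mu(G^+)\lesssim\mu(G)$.
\item[(iv)] $\mu(G\cap\{q\leq\varepsilon\mu(G)\})\lesssim\varepsilon^c\mu(G)$ for $0<\varepsilon<1$. In particular, $w(t)\lesssim t^c$.
\end{enumerate}
\end{lemma}

\begin{proof}
By an affine change of coordinates, assume that $\mu_G$ is isotropic, with density $g$. Part (i) and the second bound in (ii) follow from \eqref{eq:iso}. For the first bound in (ii), apply convexity of $\psi$ to the points $-r_0x/|x|$, $0$ and $x$.

For (iii), choose $R=R(d)\geq2r_0$ such that $f\leq f(0)/e$ on $G\cap\{|x|=R\}$, and put $\varepsilon_0=r_0/R$. Since $E_G\subseteq G$, we have $\{\ip\cdot\eta\geq-r_0\}\subseteq G$. Hence a point $x\in G^+\setminus G$ satisfies $|x|>R$ and $Rx/|x|\in G$. Log-concavity gives $f(x)\leq f(0)e^{-|x|/R}$.

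For (iv), let $\theta>0$ be small and let $P=\{g\geq\theta\}$. Then $\mu_G(P^c)\leq\theta^{1/2}\int g^{1/2}\lesssim\theta^{1/2}$. Also
\[
g((1-\theta)x)\geq g(x)^{1-\theta}g(0)^\theta\geq(1-C\theta)g(x).
\]
So $P'=\{(1-\theta)x:x\in P\}$ has $\mu_G(P')\geq1-C\theta^{1/2}$. By convexity, $P$ contains the ball of radius $\theta r_0$ about each point of $P'$. Therefore $q\gtrsim\theta^{d+1}\mu(G)$ on $P'$, and (iv) follows.
\end{proof}

We call $G$ and $G'$ \emph{$\lambda$-comparable} if
\[
\|\cdot\|_G\leq\lambda\|\cdot\|_{G'},\qquad\|z_G-z_{G'}\|_G\leq\lambda,\qquad\mu(G)\leq\lambda\mu(G'),
\]
and the same holds with $G$ and $G'$ exchanged. Composing a $\lambda$-comparison with a $\lambda'$-comparison gives a $2\lambda\lambda'$-comparison.

We shall twice interpolate between half-spaces. Suppose that $G=\{a\geq0\}$ and $G'=\{a'\geq0\}$ contain $x$, with $a'(x)>0$. Then the half-spaces
\begin{equation}\label{eq:interp}
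G_\theta=\{(1-\theta)a+\theta a'\geq0\},\qquad0\leq\theta\leq1,
\end{equation}
contain $x$, lie in $G\cup G'$, and depend continuously on $\theta$ in $\mu$-measure.

\begin{lemma}\label{lem:compare}
Let $\lambda\geq2$ and let $G,G'$ be half-spaces of positive measure.
\begin{enumerate}
\item[(i)] If $\mu(G),\mu(G')\leq\lambda\mu(G\cap G')$, then $G$ and $G'$ are $\lambda^C$-comparable.
\item[(ii)] The same conclusion holds if $\mu(G),\mu(G')\leq\lambda q(x)$ for some $x$ interior to both.
\item[(iii)] If $G$ and $G'$ are $\lambda$-comparable, then $f(x)\leq\lambda^Cf(z_G)e^{-c\|x-z_G\|_G/\lambda}$ on $G'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) It suffices to compare $G$ with $Q=G\cap G'$. Assume that $\mu_G$ is isotropic. Since $\mu_Q\leq\lambda\mu_G$, both $|z_Q|^2$ and the eigenvalues of $\Sigma_Q$ are at most $d\lambda$. The density of $\mu_Q$ is at most $C\lambda$, so $\det\Sigma_Q\gtrsim\lambda^{-2}$ by \eqref{eq:iso}. Thus the eigenvalues are also at least $\lambda^{-C}$.

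(ii) If $\mu(G\cap G')\geq q(x)/2$, apply (i). Otherwise, since $\mu(G)\geq q(x)$, some $G_\theta$ in \eqref{eq:interp} satisfies $\mu(G_\theta\cap G)=q(x)/2$. As $q(x)\leq\mu(G_\theta)\leq2\lambda q(x)$ and $G_\theta\setminus G\subseteq G'$, we get $\mu(G_\theta\cap G')\geq q(x)/2$. Apply (i) twice.

(iii) Apply Lemma~\ref{lem:cap}(ii) to $G'$, and note that $f(z_{G'})\lesssim\lambda^{d+1}f(z_G)$ by Lemma~\ref{lem:cap}(i).
\end{proof}

For $v\in S^{d-1}$ and $0<s<1$, let $H(v,s)$ be the half-space of the form $\{\ip\cdot v\geq b\}$ with measure $s$. For $s\geq1$ put $H(v,s)=\R^d$. Fix a level $0<t\leq1/2$ and write $H_v=H(v,t)$.

By Lemma~\ref{lem:cap}(i), we can fix $\delta=\delta(d)\in(0,1)$ so small that $\mu(H_u\triangle H_v)\leq\delta t$ implies $\frac12E_{H_u}\subseteq H_v$. Choose a maximal set $u_1,\ldots,u_m\in S^{d-1}$ such that $\mu(H_{u_i}\triangle H_{u_j})>\delta t$ for $i\neq j$. It is finite by (P1). Put $H_i=H_{u_i}$, and let $z_i$, $\|\cdot\|_i$, $E_i$, $\eta_i$, $H_i^+$ be the objects attached to $H_i$ above. For $\lambda\geq2$ define
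\[
S_i=\{v:\mu(H_v\triangle H_i)\leq\delta t\},\qquad
U_i(\lambda)=\bigcup_{v\in S_i}H(v,\lambda t),\qquad
\rho_i(x)=1+\|x-z_i\|_i.
\]
The closed sets $S_i$ cover the sphere. Hence every half-space of measure at most $\lambda t$ lies in some $U_i(\lambda)$.

For $v\in S_i$, Lemma~\ref{lem:compare}(i) shows that $H_v$ is $C$-comparable to $H_i$, and that $H(v,\lambda t)$ is $\lambda^C$-comparable to $H_i$. By Lemma~\ref{lem:compare}(iii),
\begin{equation}\label{eq:decay}
f(x)\leq\lambda^Cf(z_i)\exp\bigl(-\lambda^{-C}\rho_i(x)\bigr)\quad\text{on }U_i(\lambda),
\qquad\int_{U_i(\lambda)}\rho_i^{8d}\,d\mu\leq\lambda^Ct.
\end{equation}

\begin{lemma}\label{lem:count}
Let $\lambda,A\geq2$.
\begin{enumerate}
\item[(i)] Each $H_i$ is $\lambda$-comparable to at most $\lambda^C$ of the $H_j$.
\item[(ii)] A point $x$ with $q(x)\geq t/A$ lies in at most $(\lambda A)^C$ of the sets $U_i(\lambda)$.
\item[(iii)] If $t$ is small enough in terms of $d$, then $m\gtrsim\log\log(1/t)$.
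\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemma~\ref{lem:compare}(iii), the union $U$ of these $H_j$ has measure at most $\lambda^Ct$. Apply (P1) to $\mu_U$.

(ii) If $x\in U_i(\lambda)$, then $x$ is interior to $H(v,2\lambda t)$ for some $v\in S_i$. By Lemma~\ref{lem:compare}(ii), all the corresponding $H_i$ are $(\lambda A)^C$-comparable to each other. Apply (i).

(iii) The sphere is connected, so the intersection graph of the $S_i$ is connected. Therefore the ball $B=\{\|x-z_1\|_1\leq R\}$ with $R=C^m$ contains $z_{H_v}$ for every $v$. The set $F_t$ misses the interior of $H_v$, so $h_{F_t}(v)\leq\ip{z_{H_v}}v\leq h_B(v)$. Thus $F_t\subseteq B$. Parts (iv) and (ii) of Lemma~\ref{lem:cap} now give $1/2\leq\mu(F_t)\lesssim tR^de^{CR}$. Hence $C^m\gtrsim\log(1/t)$.
\end{proof}

\section{An $L^2$ inequality for half-spaces}

We begin with an analytic lemma.

\begin{lemma}\label{lem:kernel}
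Let $a$ and $b$ be real Borel functions on Borel sets $\mathcal X,\mathcal Y\subseteq\R^d$. Suppose that
\[
\Gamma(x,\xi)=a(x)+b(\xi)-\ip x\xi\geq0\qquad\text{on }\mathcal X\times\mathcal Y.
\]
Then the integral operator with kernel $(1+\Gamma)^{-d}$ maps $L^2(\mathcal Y,d\xi)$ to $L^2(\mathcal X,dx)$ with norm at most $C$.
\end{lemma}

\begin{proof}
Let $g,h\in L^1\cap L^2$ have unit $L^2$ norms, and set
\[
J(\zeta)=\zeta^{d/2}\int_{\mathcal X}\int_{\mathcal Y}g(x)h(\xi)e^{-\zeta\Gamma(x,\xi)}\,d\xi\,dx,\qquad{\rm Re}\,\zeta\geq0.
\]
Since $\Gamma\geq0$, the function $J$ is continuous on the closed half-plane, holomorphic inside, and $O(|\zeta|^{d/2})$. For $\zeta=iy$, the kernel equals $e^{iy\ip x\xi}$ times a unimodular function of $x$ and a unimodular function of $\xi$. Plancherel's theorem therefore gives $|J(iy)|\leq(2\pi)^{d/2}$. By the Phragm\'en--Lindel\"of principle, this bound holds on the whole half-plane.

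Thus the kernel $e^{-\tau\Gamma}$ has norm at most $(2\pi/\tau)^{d/2}$ for every $\tau>0$. To conclude, use
\[
(1+\Gamma)^{-d}=\frac1{(d-1)!}\int_0^\infty\tau^{d-1}e^{-\tau}e^{-\tau\Gamma}\,d\tau.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:L2}
For all $\lambda\geq2$ and $a_1,\ldots,a_m\geq0$,
\[
\int\Bigl(\sum_ia_i\,\rho_i^{2d}\,\one_{U_i(\lambda)}\Bigr)^2d\mu\leq\lambda^C\,t\sum_ia_i^2.
\]
\end{theorem}

\begin{proof}
We work on $\mathcal X=\{f>0\}$. For $s\in\mathbb Z$ let
\[
\psi_s=(\psi-s)_+,\qquad\psi_s^*(\xi)=\sup_{x\in\mathcal X}\bigl(\ip x\xi-\psi_s(x)\bigr),\qquad
\Gamma_s(x,\xi)=\psi_s(x)+\psi_s^*(\xi)-\ip x\xi\geq0.
\]
Let $L_s$ be the operator of Lemma~\ref{lem:kernel} for $\Gamma_s$, with $\mathcal Y=\{\psi_s^*<\infty\}$. For a small constant $\kappa=\kappa(d)>0$, put
\[
s_i=\lfloor\psi(z_i)\rfloor,\qquad B_i=\{\xi:\|\xi-\kappa\eta_i\|_i^*\leq\kappa\varepsilon_0/2\}.
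\]
Since $\vol_d(B_i)\vol_d(E_i)\asymp1$, Lemma~\ref{lem:cap}(i) gives
\begin{equation}\label{eq:Bi}
e^{-s_i}/\vol_d(B_i)\asymp t.
\end{equation}

\begin{claim}\label{cl:gap}
If $\xi\in B_i$ and $x\in\mathcal X$, then $c\rho_i(x)-C\leq\Gamma_{s_i}(x,\xi)\leq\psi_{s_i}(x)+C\rho_i(x)$.
\end{claim}

\begin{proof}
Let $\Theta(x)=\psi_{s_i}(x)-\ip{x-z_i}\xi$, so that $\Gamma_{s_i}(\cdot,\xi)=\Theta-\inf\Theta$. On $H_i^+$ we have $\psi_{s_i}\geq c\rho_i-C$ by Lemma~\ref{lem:cap}(iii), while $|\ip{x-z_i}\xi|\leq2\kappa\rho_i(x)$. Outside $H_i^+$ we have $-\ip{x-z_i}\xi\geq\kappa\varepsilon_0\|x-z_i\|_i/2$. So, if $\kappa$ is small, $\Theta\geq c\rho_i-C$ everywhere. Since $\Theta(z_i)\leq1$, it follows that $-C\leq\inf\Theta\leq1$. This gives both bounds.
\end{proof}

\begin{claim}\label{cl:overlap}
For each $s$, a point $\xi$ lies in at most $C$ of the sets $B_i$ with $s_i=s$.
\end{claim}

\begin{proof}
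Let $\xi\in B_i\cap B_j$ and $s_i=s_j=s$. The upper bound of Claim~\ref{cl:gap} for $j$ gives $\Gamma_s(\cdot,\xi)\leq C$ on $E_j$. The lower bound for $i$ then gives $\rho_i\leq C$ on $E_j$. Likewise $\rho_j\leq C$ on $E_i$. Thus $H_i$ and $H_j$ are $C$-comparable, and Lemma~\ref{lem:count}(i) applies.
\end{proof}

Let $x\in U_i(\lambda)\cap\mathcal X$ and put $y=\psi(x)-s_i$. By \eqref{eq:decay}, we have $y\geq-C\log\lambda$ and $\rho_i(x)\leq\lambda^C(1+y_+)$. So for every $\xi\in B_i$, Claim~\ref{cl:gap} yields
\[
f(x)^{1/2}\rho_i(x)^{2d}\bigl(1+\Gamma_{s_i}(x,\xi)\bigr)^d
\leq\lambda^Ce^{-s_i/2}e^{-y/2}(1+y_+)^{3d}\leq\lambda^Ce^{-s_i/2}e^{-|y|/4}.
\]
Divide by $(1+\Gamma_{s_i})^d$, average over $\xi\in B_i$, and sum over $i$. We obtain
\[
f^{1/2}\sum_ia_i\rho_i^{2d}\one_{U_i(\lambda)}\leq\lambda^C\sum_{s\in\mathbb Z}e^{-|\psi-s|/4}L_s\varphi_s,
\qquad\varphi_s=e^{-s/2}\sum_{i:\,s_i=s}\frac{a_i\one_{B_i}}{\vol_d(B_i)}.
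\]
By Cauchy--Schwarz in $s$ and Lemma~\ref{lem:kernel}, the integral in the theorem is at most $\lambda^C\sum_s\int\varphi_s^2\,d\xi$. Claim~\ref{cl:overlap} and \eqref{eq:Bi} bound this by $\lambda^Ct\sum_ia_i^2$.
\end{proof}

\begin{corollary}\label{cor:L2}
\leavevmode
\begin{enumerate}
\item[(i)] The operator $T_\lambda h=\sum_i\one_{U_i(\lambda)}\int_{U_i(\lambda)}h\,d\mu$ has norm at most $\lambda^Ct$ on $L^2(\mu)$.
\item[(ii)] Let $Q_i\subseteq E_i$ with $\mu(Q_i)\gtrsim t$. If $h\geq0$ and $h\geq a_i\geq0$ on $Q_i$ for each $i$, then $\int h^2\,d\mu\gtrsim t\sum_ia_i^2$.
\item[(iii)] $mt\asymp w(t)$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), write $T_\lambda=SS^*$, where $S(a)=\sum_ia_i\one_{U_i(\lambda)}$. For (ii), Cauchy--Schwarz and the theorem give
\[
t\sum_ia_i^2\lesssim\int h\sum_ia_i\one_{Q_i}\,d\mu\lesssim\|h\|_{L^2(\mu)}\Bigl(t\sum_ia_i^2\Bigr)^{1/2}.
\]
For (iii), note that $\bigcup_iE_i\subseteq\{q\leq t\}\subseteq\bigcup_iU_i(2)$. Apply (ii) to $h=\one_{\{q\leq t\}}$, and use \eqref{eq:decay} for the other direction.
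\end{proof}

The next estimate shows that points of very small depth contribute little. It is needed only for the central limit theorem.

\begin{proposition}\label{prop:gain}
For all $\lambda,A\geq2$ and $a_1,\ldots,a_m\geq0$,
\[
\int_{\{q\leq t/A\}}\Bigl(\sum_ia_i\rho_i^d\,\one_{U_i(\lambda)}\Bigr)^2d\mu\leq\lambda^CA^{-c}\,t\sum_ia_i^2.
\]
\end{proposition}

\begin{proof}
Let $h=\sum_ia_i\one_{U_i(\lambda)}$ and $I(s)=\int_{\{q\leq s\}}h^2\,d\mu$. The integrand in the proposition is at most $h\sum_ia_i\rho_i^{2d}\one_{U_i(\lambda)}$. By Cauchy--Schwarz and Theorem~\ref{thm:L2}, it therefore suffices to prove $I(t/A)\lesssim A^{-c}I(t)$.

By Lemma~\ref{lem:cap}(iv), there is $c_1=c_1(d)\in(0,1)$ such that $\mu(G\cap\{q\leq c_1s\})\leq s/2$ for every half-space $G$ of measure $2s$. Fix $s\leq t/2$ and let $\Sigma=\{c_1s<q\leq2s\}$. Let $U_j'(2)$ and $T_2'$ be the sets and the operator constructed at level $s$ in place of $t$.

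Suppose that $q(x)<s$ and $x\in U_i(\lambda)$. Then $x$ lies in a half-space $G\subseteq U_i(\lambda)$ with $\mu(G)\geq2s$. It also lies in the interior of a half-space $G'$ with $\mu(G')\leq s$. Choose $G_\theta$ in \eqref{eq:interp} with $\mu(G_\theta)=2s$. Then $\mu(G_\theta\cap G)\geq s$ and $q\leq2s$ on $G_\theta$, so
\[
\mu(G_\theta\cap U_i(\lambda)\cap\Sigma)\geq s/2.
\]
Since $x\in G_\theta\subseteq U_j'(2)$ for some $j$, we get $T_2'(\one_{U_i(\lambda)}\one_\Sigma)(x)\geq s/2$. Summing over $i$ gives $h\leq(2/s)\,T_2'(h\one_\Sigma)$ on $\{q<s\}$. By Corollary~\ref{cor:L2}(i) at level $s$,
\[
I(c_1s)\leq C\int_\Sigma h^2\,d\mu=C\bigl(I(2s)-I(c_1s)\bigr).
\]
Hence $I(c_1s)\leq\frac C{C+1}I(2s)$ for all $s\leq t/2$. Iterating this inequality completes the proof.
\end{proof}

\section{The upper bounds}

From now on $t=1/n$, so that $m\asymp M_n$ by Corollary~\ref{cor:L2}(iii). Let $\Phi$ be $V_\ell$ or $f_\ell$. We attach to it the weights
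\[
\omega_i=\int_{\{L:\,L\cap S_i\neq\emptyset\}}\vol_\ell(P_LE_i)\,dL\quad\text{if }\Phi=V_\ell,\qquad\omega_i=1\quad\text{if }\Phi=f_\ell,
\]
and set
\[
\Omega=\sum_i\omega_i^2,\qquad N_\lambda=\sum_i\omega_i\rho_i^d\,\one_{U_i(\lambda)}.
\]
Our aim is to show that $\Var(\Phi(K_n))\asymp\Omega$. We start with a deterministic estimate.

\begin{lemma}\label{lem:det}
Let $K$ be a convex body and $\lambda_i\geq2$. Suppose that, for all $i$ and all $v\in S_i$, the body $K$ meets $H(v,\lambda_it)$ and $\rho_i\leq R_i$ on $K^v$. Then
\[
0\leq V_\ell(\conv\{K,x\})-V_\ell(K)\lesssim\sum_i\omega_iR_i^d\rho_i(x)^d\,\one_{U_i(\lambda_i)}(x).
\]
\end{lemma}

\begin{proof}
Fix $L$ and a point $p\in P_L\conv\{K,x\}\setminus P_LK$. The ray from $P_Lx$ through some such segment first meets $P_LK$ at a point $y$ with $p\in[P_Lx,y]$. Separating this segment from $P_LK$, we find a unit vector $v\in L$ such that $x\in G_v(K)$ and $y\in P_L(K^v)$.

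Choose $i$ with $v\in S_i$. Then $L\cap S_i\neq\emptyset$ and $x\in H(v,\lambda_it)\subseteq U_i(\lambda_i)$. Moreover, $p$ lies in the projection of the ball $\{\rho_i\leq R_i\rho_i(x)\}$. This projection has volume at most $C(R_i\rho_i(x))^d\vol_\ell(P_LE_i)$. Sum over $i$ and apply Kubota's formula.
\end{proof}

Now let $K=K_{n-1}$ and define
\[
D(x)=\Phi(\conv\{K,x\})-\Phi(K).
\]
Let $\lambda_i$ be the least $\lambda\in\mathbb D:=\{2,4,8,\ldots\}$ such that $K$ meets $H(v,\lambda t)$ for every $v\in S_i$.

\begin{lemma}\label{lem:envelope}
For $\lambda\in\mathbb D$ we have $\Prob(\lambda_i=\lambda)\leq\lambda^Ce^{-c\lambda}$. Moreover, there is $c_2=c_2(d)>0$ such that for every $x$,
\[
\bigl(\E D(x)^4\bigr)^{1/4}\lesssim N(x):=\sum_{\lambda\in\mathbb D}e^{-c_2\lambda}N_\lambda(x).
\]
\end{lemma}

\begin{proof}
Fix $\lambda\in\mathbb D$ with $\lambda t<1$, and use coordinates in which $\mu_{H_i}$ is isotropic. For $v\in S_i$, the ellipsoid $E_{H(v,\lambda t)}$ has the form $z+AB_2^d$ with $|z|,\|A\|,\|A^{-1}\|\leq\lambda^C$. Taking a fine net of the pairs $(z,A)$, we select at most $\lambda^C$ of these ellipsoids so that every ellipsoid of the family contains $\frac12E$ for some selected $E$. Each such $\frac12E$ has measure at least $c\lambda t$, and if $\lambda_i>\lambda$, then one of them contains no sample point. Thus $\Prob(\lambda_i>\lambda)\leq\lambda^Ce^{-c\lambda}$. If $\lambda t\geq1$, this probability is zero. The first assertion follows.

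Put $R_{i,\lambda}=\sum_{j<n}\rho_i(X_j)\one_{U_i(\lambda)}(X_j)$. Expanding the power and using \eqref{eq:decay}, we get $\E R_{i,\lambda}^{8d}\leq\lambda^C$. For $v\in S_i$, all vertices of $K^v$ lie in $U_i(\lambda_i)$. Hence $\rho_i\leq R_{i,\lambda_i}$ on $K^v$. Also, $K$ is almost surely simplicial, and at most $R_{i,\lambda_i}^d$ of its facets have outer normal in $S_i$. Such a facet is visible from $x$ only if $x\in U_i(\lambda_i)$.

For $\Phi=f_\ell$, the quantity $|D(x)|$ is at most $C$ times the number of facets visible from $x$. For $\Phi=V_\ell$ we use Lemma~\ref{lem:det}. In both cases,
\[
|D(x)|\lesssim\sum_{\lambda\in\mathbb D}\sum_i\one_{\{\lambda_i=\lambda\}}R_{i,\lambda}^d\;\omega_i\rho_i(x)^d\,\one_{U_i(\lambda)}(x).
\]
By Cauchy--Schwarz, $\one_{\{\lambda_i=\lambda\}}R_{i,\lambda}^d$ has $L^4$ norm at most $\lambda^Ce^{-c\lambda}$. Minkowski's inequality finishes the proof.
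\end{proof}

Theorem~\ref{thm:L2}, \eqref{eq:decay} and Corollary~\ref{cor:L2}(iii) give
\begin{equation}\label{eq:N}
\int N^2\,d\mu\lesssim t\Omega,\qquad
\Bigl(\int N\,d\mu\Bigr)^2\lesssim t^2\Bigl(\sum_i\omega_i\Bigr)^2\leq t^2m\Omega\lesssim w(t)\,t\Omega.
\end{equation}
Let $\mathcal F_k=\sigma(X_1,\ldots,X_k)$ and $g_k(x)=\E[D(x)\mid\mathcal F_{k-1}]$ for $1\leq k\leq n$. Since $\Phi(K_n)$ is symmetric in the sample, its Doob martingale decomposition is
\begin{equation}\label{eq:doob}
\Phi(K_n)-\E\Phi(K_n)=\sum_{k=1}^n\Bigl(g_k(X_k)-\int g_k\,d\mu\Bigr).
\end{equation}
By orthogonality, Lemma~\ref{lem:envelope} and \eqref{eq:N}, we conclude that
\begin{equation}\label{eq:var}
\sum_{k=1}^n\E\int g_k^2\,d\mu-Cw(t)\,\Omega\;\leq\;\Var\bigl(\Phi(K_n)\bigr)\;\leq\;\sum_{k=1}^n\E\int g_k^2\,d\mu\;\lesssim\;\Omega.
\end{equation}
This is the upper bound. Since $w(t)\lesssim n^{-c}$, the lower bound will follow once we show that $\sum_k\E\int g_k^2\,d\mu\gtrsim\Omega$.

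\section{Lower bound for the intrinsic volumes}

In this section $\Phi=V_\ell$. We write $F=F_t$ and $\Delta(x)=V_\ell(\conv\{F,x\})-V_\ell(F)$. By Lemma~\ref{lem:cap}(i), there is a constant $C_0\geq2$ such that, for every $v$,
\begin{equation}\label{eq:deep}
\tfrac12E_{H(v,C_0t)}\subseteq\{q>t\}\subseteq F\setminus H_v.
\end{equation}

\begin{lemma}\label{lem:lowV}
For $x\in\frac14E_i$ we have $\Delta(x)\gtrsim\omega_i$ and $\E D(x)\gtrsim\omega_i$.
\end{lemma}

\begin{proof}
Let $L$ contain some $v\in S_i$, and put $G=H(v,C_0t)$. Suppose that a convex body $Q$ misses the interior of $H_v$ and contains $\theta E_G$, where $\theta=\theta(d)>0$ is small.

Since $G$ and $H_i$ are $C$-comparable, the image of $\theta E_G$ under a homothety with center $x$ and small constant ratio lies in $\frac12E_i\subseteq H_v$. This image lies in $\conv\{Q,x\}$ and contains a translate of $cE_i$. As $v\in L$, its projection meets $P_LQ$ in a null set. Hence
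\[
\vol_\ell(P_L\conv\{Q,x\})-\vol_\ell(P_LQ)\gtrsim\vol_\ell(P_LE_i).
\]

By \eqref{eq:deep}, this applies to $Q=F$. It applies to $Q=K_{n-1}$ with probability at least $c$. Indeed, use (P4) with $H_v$ and with $d+1$ small $\|\cdot\|_G$-balls in $\frac12E_G$, placed around the vertices of a regular simplex centered at $z_G$. Integration over $L$ proves both claims.
\end{proof}

\begin{lemma}\label{lem:upF}
We have $\Delta\lesssim N_{C_0}$.
\end{lemma}

\begin{proof}
Let $v\in S_i$ and $G=H(v,C_0t)$, and let $z=z_G$ and $\eta$ be as in Lemma~\ref{lem:cap}(iii). By \eqref{eq:deep}, $z\in F\cap G$. In view of Lemma~\ref{lem:det} and the comparability of $G$ and $H_i$, it suffices to show that $R:=\|y-z\|_G\leq C$ for every $y\in F^v$.

Since $z\in F$, we have $\ip{y-z}\eta\geq0$. Choose $\eta'$ with $\|\eta'\|_G^*=1$ and $\ip{y-z}{\eta'}=R$. The half-space $G'=\{x:\ip{x-y}{\eta+\varepsilon_0\eta'}\geq0\}$ contains $y$, and its points satisfy $\ip{x-z}{\eta+\varepsilon_0\eta'}\geq\varepsilon_0R$. Hence
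\[
G'\subseteq G^+\cap\{x:\|x-z\|_G\geq\varepsilon_0R/2\}.
\]
Lemma~\ref{lem:cap}(iii) now gives $t\leq q(y)\leq\mu(G')\lesssim e^{-cR}t$, so $R\leq C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:V}]
Lemma~\ref{lem:lowV} and Corollary~\ref{cor:L2}(ii) give
\[
\E\int g_k^2\,d\mu\geq\int\bigl(\E D(x)\bigr)^2d\mu(x)\gtrsim t\Omega,\qquad\int\Delta^2\,d\mu\gtrsim t\Omega.
\]
By \eqref{eq:var}, the first estimate implies $\Var(V_\ell(K_n))\asymp\Omega$. By Lemma~\ref{lem:upF} and Theorem~\ref{thm:L2}, the second can be reversed. Thus $n\int\Delta^2\,d\mu\asymp\Omega$ as well.
\end{proof}

\section{Lower bound for the number of faces}

In this section $\Phi=f_\ell$, so $\Omega=m$.

\begin{lemma}\label{lem:stack}
For every $i$ there are disjoint sets $Q_i^0,\ldots,Q_i^d\subseteq E_i$, each of measure $\asymp t$, with the following property. Suppose that each of $Q_i^1,\ldots,Q_i^d$ contains exactly one of $X_1,\ldots,X_{n-1}$, and that none of the remaining points lies in $H_i^+$. Then $D(x)\geq1$ for every $x\in Q_i^0$.
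\end{lemma}

\begin{proof}
Choose coordinates in which $\mu_{H_i}$ is isotropic and $\eta_i=e_d$. Every $p\notin H_i^+$ satisfies $|p|>r_0$ and $p_d<-\varepsilon_0|p|$. Let $y_1,\ldots,y_d\in e_d^\perp$ be the vertices of a regular simplex $P$ with center $0$ and circumradius $r_0/2$. Let $y_0=\frac{\varepsilon_0r_0}{4d}e_d$.

For $p\notin H_i^+$, the segment $[y_0,p]$ crosses $e_d^\perp$ at an angle bounded away from zero. The crossing point has norm at most $r_0/(4d)$, which is less than half the inradius of $P$. We can therefore choose disjoint balls $Q_i^j$ of radius $c$ about the $y_j$ so that the following persists when each $y_j$ moves in $Q_i^j$: the hyperplane spanned by $P=\conv\{y_1,\ldots,y_d\}$ strictly separates $y_0$ from every $p\notin H_i^+$, and $[y_0,p]$ meets the relative interior of $P$.

In the situation of the lemma, take $y_0=x$ and let $y_1,\ldots,y_d$ be the sample points. Then $P$ is a facet of $K_{n-1}$, and $x$ lies beyond $P$. Every segment from $x$ to a point of $K_{n-1}\setminus P$ crosses the relative interior of $P$, so $x$ lies beneath all other facets. Thus adding $x$ stacks a simplex onto $P$. This increases $f_\ell$ by $\binom d\ell$ if $\ell\leq d-2$, and by $d-1$ if $\ell=d-1$.
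\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:f}]
Let $\beta\in(0,1/2)$ be small and let $(1-\beta)n\leq k\leq n$. Let $\mathcal A\in\mathcal F_{k-1}$ be the event that $X_1,\ldots,X_{k-1}$ form the configuration of Lemma~\ref{lem:stack}. Let $\mathcal B$ be the event that $X_k,\ldots,X_{n-1}\notin H_i^+$. These events are independent. Since $\mu(H_i^+)\lesssim t$, we have $\Prob(\mathcal B^c)\leq C\beta$, and $\Prob(\mathcal A)\geq c$ by (P4). For $x\in Q_i^0$ it follows that
\begin{align*}
\bigl(\E g_k(x)^2\bigr)^{1/2}\geq\E[D(x)\one_{\mathcal A}]
&\geq\Prob(\mathcal A)\Prob(\mathcal B)-\bigl(\E D(x)^2\bigr)^{1/2}\Prob(\mathcal B^c)^{1/2}\\
&\geq c-C\beta^{1/2}N(x).
\end{align*}
Apply Corollary~\ref{cor:L2}(ii) to $h=(\E g_k^2)^{1/2}+C\beta^{1/2}N$ and use \eqref{eq:N}. We get
\[
\Bigl(\E\int g_k^2\,d\mu\Bigr)^{1/2}\geq(c-C\beta^{1/2})(mt)^{1/2},
\]
with $c,C$ independent of $\beta$. Fix $\beta=\beta(d)$ small enough and sum over these values of $k$. Then \eqref{eq:var} yields $\Var(f_\ell(K_n))\asymp m\asymp M_n$. Finally, $m\gtrsim\log\log n$ by Lemma~\ref{lem:count}(iii).
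\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:body}]
For $\Phi=V_d$ we have $\omega_i=\vol_d(E_i)\asymp t$ by Lemma~\ref{lem:cap}(i). Hence $\Omega\asymp mt^2\asymp M_n/n^2$. The statement on faces is Theorem~\ref{thm:f}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:radial}]
Write $r=r_n$, $h=h_n$ and $w=w(1/n)$. Then $F=rB_2^d$ and $w=\Prob(|X_1|>r)$. The variable $|X_1|$ has a log-concave density. Therefore $\Prob(|X_1|>r+s)\leq w^{1+s/r}$ for $s\geq0$, and so $h\leq r/\log(1/w)\lesssim r$.

Let $Y$ be distributed as $|X_1|-r$ conditioned on $|X_1|>r$. It is non-negative and log-concave with mean $h$. Thus $\Prob(Y\geq h)\geq1/e$, and $\E Y^p\lesssim h^p$ for $0<p\leq d+1$.

Let $|x|=r+s$ and put $\vartheta(s)=(s/(r+s))^{(d-1)/2}$. The set $\{v\in S^{d-1}:\ip xv\geq r\}$ has spherical measure $\asymp\vartheta(s)$. In each subspace $L$, the volume added to the ball by $P_Lx$ equals $\ell^{-1}r^{\ell-1}\int_{S^{d-1}\cap L}(\ip xv-r)_+\,dv$. By Kubota's formula,
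\[
\Delta(x)\asymp r^{\ell-1}\int_{S^{d-1}}(\ip xv-r)_+\,dv\asymp r^{\ell-1}s\,\vartheta(s).
\]
Averaging the identity $\mu(H_v)=1/n$ over $v$ gives $1/n\asymp w\,\E\vartheta(Y)\asymp w\,(h/r)^{(d-1)/2}$. Hence $M_n\asymp(r/h)^{(d-1)/2}$, and
\[
n\int\Delta^2\,d\mu\asymp M_n\,r^{2\ell-2}\,\E\bigl[Y^2\vartheta(Y)^2\bigr]\asymp r^{2\ell-(d+3)/2}h^{(d+3)/2}.
\]
Now apply Theorems~\ref{thm:V} and~\ref{thm:f}.
\end{proof}

\begin{remark}\label{rem:PP}
Denote the parameters of \cite{PP} by $\tilde r_n,\tilde h_n$. By \cite[Section~3]{PP}, the half-space $\{x_1\geq\tilde r_n\}$ has measure between $c(\mu)/n$ and $C/n$, we have $\tilde h_n\leq\tilde r_n$, and the density drops by the factor $e$ between the radii $\tilde r_n$ and $\tilde r_n+\tilde h_n$. By log-concavity, the mean excess of $|X_1|$ over $\tilde r_n$ is $\asymp\tilde h_n$.

The computation above shows that the mean excess of $|X_1|$ over a large quantile $r$ is comparable to that of the first coordinate. The latter is comparable to the standard deviation of $x_1$ under $\mu_{\{x_1\geq r\}}$, because its density is log-concave and decreasing. Lemma~\ref{lem:compare}(i) therefore gives $\tilde h_n\asymp h_n$ and $\tilde r_n\asymp r_n$ for large $n$, with constants depending on $\mu$.
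\end{remark}

\section{The central limit theorem}

We prove a bound that holds for every log-concave $\mu$ and for each of our functionals.

\begin{theorem}\label{thm:general}
Let $\gamma=\max_i\omega_i^2/\Omega$. Then $\Kol(\Phi(K_n))\lesssim\gamma^c$.
\end{theorem}

\begin{proof}
Recall that $K=K_{n-1}$ and $\Var(\Phi(K_n))\asymp\Omega$. Since $\gamma\geq1/m\gtrsim t$, we have $w(t)\lesssim\gamma^c$. Let $A\geq2$ be a parameter and put $W=\{q<t/A\}$. Let $\mathcal G_x$ be the event that $x\notin K$ and that $\mu(G_v(K))\leq At$ whenever $v\neq0$ and $x\in G_v(K)$. Define
\[
\widetilde D(x)=\begin{cases}D(x),&\text{if }x\notin W,\ \mathcal G_x\text{ occurs and }|D(x)|\leq AN(x),\\0,&\text{otherwise.}\end{cases}
\]

\begin{claim}\label{cl:error}
$\int\E(D-\widetilde D)^2\,d\mu\lesssim A^{-c}t\Omega$.
\end{claim}

\begin{proof}
The integral over $W$ is bounded by Lemma~\ref{lem:envelope} and Proposition~\ref{prop:gain}. Let $x\notin W$. If $x\in K$, then $D(x)=0$. If $x\notin K$ and $\mathcal G_x$ fails, then $x\in U_i(\lambda_i)$ for some $i$ with $\lambda_i>A$. By Lemmas~\ref{lem:count}(ii) and~\ref{lem:envelope}, this has probability at most
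\[
\sum_{\lambda\in\mathbb D,\ \lambda>A}(\lambda A)^Ce^{-c\lambda}\lesssim A^{-2}.
\]
Also $\Prob(|D(x)|>AN(x))\lesssim A^{-4}$. Cauchy--Schwarz gives $\E(D(x)-\widetilde D(x))^2\lesssim N(x)^2/A$, and \eqref{eq:N} completes the proof.
\end{proof}

\begin{claim}\label{cl:local}
$\widetilde D(x)$ depends only on the sample points in $\mathcal R(x)=\bigcup_{i:\,x\in U_i(A)}U_i(A)$.
\end{claim}

\begin{proof}
Let $K$ and $Q$ be the hulls of two samples in general position that agree in $\mathcal R(x)$. Suppose that $\mathcal G_x$ holds for $K$, and put $\mathcal C=\{v\in\R^d:\ip xv\geq h_K(v)\}$. For non-zero $v\in\mathcal C$ we have $G_v(K)\subseteq\mathcal R(x)$. Hence $h_Q(v)=h_K(v)$ and $Q^v=K^v$.

We check that $\ip xv<h_Q(v)$ for $v\notin\mathcal C$. Suppose not. Since $x\notin K$, there is $v_0$ with $\ip x{v_0}>h_K(v_0)=h_Q(v_0)$. By convexity, $\ip x\cdot>h_Q$ on $[v_0,v)$. But this segment contains a point where $\ip x\cdot=h_K$, and there $h_K=h_Q$. This is a contradiction.

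So $Q$ has the same cone $\mathcal C$ and the same faces in these directions, and $\mathcal G_x$ holds for $Q$. These data determine $D(x)$. For $f_\ell$, the faces destroyed and created are determined by the facets visible from $x$. For $V_\ell$, the volume added to $P_LK$ is the total volume of the pyramids over the facets of $P_LK$ visible from $P_Lx$, and these facets have the form $P_L(K^v)$ with $v\in\mathcal C\cap L$. The claim follows by symmetry between $K$ and $Q$.
\end{proof}

Set
\[
\tilde g_k(x)=\E[\widetilde D(x)\mid\mathcal F_{k-1}],\qquad\xi_k=\tilde g_k(X_k)-\int\tilde g_k\,d\mu,\qquad S=\sum_{k=1}^n\xi_k.
\]
By \eqref{eq:doob}, orthogonality of martingale differences and Claim~\ref{cl:error},
\begin{equation}\label{eq:approx}
\E\bigl(\Phi(K_n)-\E\Phi(K_n)-S\bigr)^2\lesssim A^{-c}\Omega.
\end{equation}
We now apply (P3) to $S$. Outside $W$, Lemma~\ref{lem:count}(ii) gives $N_\lambda^4\leq(\lambda A)^C\sum_i\omega_i^4\rho_i^{4d}\one_{U_i(\lambda)}$. By \eqref{eq:decay} and Minkowski's inequality,
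\begin{equation}\label{eq:fourth}
\int_{W^c}N^4\,d\mu\leq A^Ct\sum_i\omega_i^4\leq A^Ct\gamma\Omega^2.
\end{equation}
Since $|\tilde g_k|\leq AN\one_{W^c}$, it follows that $\sum_k\E\xi_k^4\leq A^C\gamma\Omega^2$.

The conditional variance of $S$ is
\[
V=\sum_kZ_k-\sum_k\Bigl(\int\tilde g_k\,d\mu\Bigr)^2,\qquad Z_k=\int\tilde g_k^2\,d\mu.
\]
By \eqref{eq:N}, the second sum is at most $CA^2w(t)\Omega$. To treat $Z_k$, replace one point $X_j$, $j<k$, by an independent copy $X_j'$. By Claim~\ref{cl:local}, $\tilde g_k(x)$ can change only if $X_j$ or $X_j'$ lies in $\mathcal R(x)$. Therefore $Z_k$ changes by at most
\[
A^2\bigl(\Psi(X_j)+\Psi(X_j')\bigr),\qquad\text{where }\Psi=T_A(N^2\one_{W^c}).
\]
From (P2), Corollary~\ref{cor:L2}(i) and \eqref{eq:fourth}, we obtain
\[
\Var Z_k\lesssim A^4n\int\Psi^2\,d\mu\leq A^Ct^2\gamma\Omega^2.
\]
Summing standard deviations over $k$ gives $\Var V\leq A^C(\gamma+w(t)^2)\Omega^2\leq A^C\gamma^c\Omega^2$.

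Let $A$ exceed a suitable constant. By \eqref{eq:approx}, $\Var S=(1+O(A^{-c}))\Var(\Phi(K_n))$, so (P3) yields $\Kol(S)\leq A^C\gamma^c$. Using \eqref{eq:approx} again with Chebyshev's inequality, we get
\[
\Kol(\Phi(K_n))\lesssim A^C\gamma^c+A^{-c}.
\]
We may assume that $\gamma$ is small. Taking for $A$ a sufficiently small power of $1/\gamma$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
In each case the weights are comparable to one another. They equal $1$ in (i), are $\asymp t$ times the volume of the body in (ii), and coincide by symmetry in (iii). Hence $\gamma\asymp1/m\asymp1/M_n$, and Theorem~\ref{thm:general} applies.
\end{proof}

\begin{remark}\label{rem:cube}
Let $\mu$ be uniform on $Q=[0,1]^d$ and let $\Phi=V_1$. A cap of height $s\leq1$ has volume $\gtrsim s^d$, so $V_1(Q)-\E V_1(K_n)\lesssim n^{-1/d}$. On the other hand, $\Delta\gtrsim n^{-1/d}$ on $[0,cn^{-1/d}]^d$, so $\Var(V_1(K_n))\gtrsim n^{-2/d}$ by Theorem~\ref{thm:V}. The standardized variable is therefore bounded above by a constant, and it is not asymptotically normal.
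\end{remark}

\begin{proof}[Proof of Proposition~\ref{prop:cone}]
By affine invariance, the cone may be taken to be $\{(y,s)\in\R^{d-1}\times[0,1]:|y|\leq s\}$. Put $\tau=n^{-1/d}$. For $u\in S^{d-2}$ let $a_u(y,s)=s-\ip yu$, and let $y'$ be the component of $y$ orthogonal to $u$. The cone is described by $|y'|^2\leq a_u(2s-a_u)$ and $0\leq s\leq1$. Hence its cap $\{a_u\leq b\}$ has volume $\asymp b^{d/2}$ for $b\leq1$. Points with $s-|y|\leq c\tau^2$ therefore have depth at most $1/n$, and $w(1/n)\gtrsim\tau^2$.

Conversely, let $x=(y,s)$ and $b=s-|y|$. The cone contains the points $(1\pm(1-s))x$. It also contains a horizontal ellipsoid centered at $x$, with one semi-axis $b/4$ and the others $\sqrt{sb}/4$. The convex hull of these is symmetric about $x$, so $q(x)\gtrsim(1-s)(sb)^{d/2}$. Thus
\[
w(1/n)\lesssim\int_0^1s^{d-2}\cdot\tau^2s^{-1}(1-s)^{-2/d}\,ds\lesssim\tau^2.
\]
Hence $M_n\asymp n^{(d-2)/d}$, and $\sigma^2:=\Var(V_d(K_n))\asymp\tau^{d+2}$ by Corollary~\ref{cor:body}.

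Let $s_0=\tau/(\log n)^2$ and $Q=\{(y,s):s\leq s_0,\ 0\leq s-|y|\leq\tau^2/4\}$. Then
\[
n\mu(Q)\asymp\tau(\log n)^{-2(d-1)}.
\]
Fix $x=(y,s)\in Q$ with $y\neq0$. We have $a_u(x)\leq\tau^2/2$ whenever $u$ is within distance $c\tau s_0^{-1/2}$ of $y/|y|$. Choose $J\asymp s_0^{-(d-2)/2}$ such directions $u$, at mutual distance at least $13\tau$. The sets $\{a_u\leq\tau^2,\ s\geq1/20\}$ are disjoint within the cone, since $|y/s-u|^2\leq2a_u/s$ there.

For each chosen $u$, (P4) shows that with probability at least $c$ the following holds: $K_{n-1}$ misses $\{a_u\leq\tau^2\}$ and contains a simplex of volume $\gtrsim1/n$ inside
\[
\{1/2\leq s\leq3/4,\ \ 2\tau^2\leq a_u\leq3\tau^2,\ \ |y'|\leq\tau\}.
\]
The image of this simplex under the homothety with center $x$ and ratio $1/10$ lies in $\conv\{K_{n-1},x\}\setminus K_{n-1}$ and in $\{a_u\leq\tau^2,\ s\geq1/20\}$. The number of successful directions is at most $J$ and has mean at least $cJ$. So, with probability at least $c$,
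\[
D(x)\gtrsim J/n\asymp\sigma(\log n)^{d-2}\geq\sigma\log n.
\]

By Lemma~\ref{lem:envelope} and \eqref{eq:N}, $\E(V_d(K_n)-V_d(K_{n-1}))^2\lesssim\sigma^2/n$. Chebyshev's inequality then shows that $V_d(K_{n-1})\geq\E V_d(K_n)-\sigma\sqrt{\log n}$ with probability $1-o(1)$. Also $X_1,\ldots,X_{n-1}\notin Q$ with probability $1-o(1)$. Summing over the $n$ disjoint events that $X_k$ is the only sample point in $Q$, we get
\[
\Prob\bigl(V_d(K_n)-\E V_d(K_n)\geq c\sigma\log n\bigr)\gtrsim n\mu(Q).
\]
The corresponding Gaussian tail is at most $e^{-c(\log n)^2}$, which is negligible. Since $\tau\asymp M_n^{-1/(d-2)}$, the proposition follows.
\end{proof}

\bigskip
\noindent\textbf{Keywords.} Random polytopes; log-concave measures; floating bodies; variance bounds; central limit theorem.

\noindent\textbf{Mathematics Subject Classification (2020).} Primary: 60D05; Secondary: 52A22, 52B05, 60F05.

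\end{document}
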